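\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\def\ge{\geqslant}
\def\le{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlinear Fourier restriction]{The restriction theorem for the parabola holds for the nonlinear Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fefferman--Zygmund restriction theorem for the scattering transform of the Dirac equation, in the whole range of exponents beyond the Stein--Tomas one. As a result, the defocusing cubic Schr\"odinger equation on the line obeys the corresponding Fourier--Lebesgue Strichartz estimates globally in time, for data of any size and possibly of infinite mass. The proof rests on an exact Morawetz identity whose weight is the argument of the transmission coefficient.
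\end{abstract}

\maketitle

\section{Krein systems, the cubic Schr\"odinger flow, and the restriction problem}

Let $u\in\Sch(\R)$ and $k=\xi+i\eta$, $\eta\ge0$. We work with the Krein system on the line
\begin{equation}\label{krein}
\partial_x\begin{pmatrix}\fA\\ \fB\end{pmatrix}
=U\begin{pmatrix}\fA\\ \fB\end{pmatrix},\qquad
U=\begin{pmatrix}0&\bar u\\ u&ik\end{pmatrix},\qquad
\lim_{x\to-\infty}\begin{pmatrix}\fA(x,k)\\ \fB(x,k)\end{pmatrix}=\begin{pmatrix}1\\0\end{pmatrix},
\end{equation}
which is the Dirac equation up to the scalar factor $e^{ikx/2}$. In the notation of \cite{DKr,Den}, the potential is $A=-\bar u$ and our $\fB$ is $\fB^*$. The nonlinear Fourier transform of $u$ is the pair
\[
a(k)=\lim_{x\to+\infty}\fA(x,k),\qquad b(\xi)=\lim_{x\to+\infty}e^{-i\xi x}\fB(x,\xi).
\]
One has $|a|^2=1+|b|^2$ on $\R$, and $b=\widehat u$ to first order in $u$. The role of $|\widehat u|^2$ is played by
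\[
\rho=\log|a|^2 .
\]

A basic problem of the subject is to find out which theorems of Fourier analysis survive in this setting (see \cite{TT}). Plancherel's theorem does, since $\int_\R\rho\,d\xi=2\pi\|u\|_2^2$. So does the Hausdorff--Young inequality. This follows from the work of Christ and Kiselev \cite{CK}, and Suragan \cite{Sur} recently obtained it with a uniform constant. On the other hand, Denisov \cite{Den} disproved the strong form of the nonlinear Carleson conjecture. He found $u\in L^2$ for which $\sup_x|\arg\fA(x,\xi)|$ is infinite on a whole interval of $\xi$. Here we take up the Fourier restriction theorem. The weaker form of the Carleson conjecture is not addressed.

The restriction theorem for the parabola, due to Fefferman and Stein \cite{Fef} and Zygmund \cite{Zyg}, says in its adjoint form that
\begin{equation}\label{lin}
\Bigl\|\int_\R e^{i(x\xi-t\xi^2)}g(\xi)\,d\xi\Bigr\|_{L^q(\R^2)}\le C(q)\|g\|_p,\qquad \frac3q+\frac1p=1,\quad q>4 .
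\end{equation}
The case $p=2$, $q=6$ is the Stein--Tomas--Strichartz inequality, and $p<2$ follows from it by interpolation. Our subject is the remaining range $2<p<4$, which is classically reached through orthogonality in $L^4(\R^2)$. There, \eqref{lin} also holds in the mixed norms $L^s_tL^q_x$ (see \cite{Gr}) with
\begin{equation}\label{adm}
\frac2s+\frac1q+\frac1p=1,\qquad 4\le s<\infty,\qquad 2<p<q<\infty .
\end{equation}
These conditions force $p<4$. They allow $s=q\in(4,6)$, as well as $s=4$, $q\in(4,\infty)$.

The operator in \eqref{lin} multiplies by $e^{-it\xi^2}$ and inverts the Fourier transform. Doing the same with $b$ produces the solution of the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+u_{xx}=2|u|^2u,\qquad u(0,\cdot)=u_0 .
\end{equation}
Indeed, for $u_0\in\Sch(\R)$ this equation has a global solution $u\in C^\infty(\R;\Sch(\R))$, along which $a$ is constant and $b$ is multiplied by $e^{-it\xi^2}$ (see \cite{FT} and Lemma \ref{jost}). So \eqref{lin} has two natural nonlinear counterparts. Assume \eqref{adm}.\medskip

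\noindent{\bf Q1} (restriction for the nonlinear Fourier transform). {\it Is $\|u\|_{L^s_tL^q_x}$ at most a constant times $\|\sqrt\rho\|_{L^p(\R)}$?}\medskip

\noindent{\bf Q2} (restriction for the nonlinear flow). {\it Is it at most a constant times $\|\widehat{u_0}\|_{L^p(\R)}$?}\medskip

The closest earlier results lie at the excluded endpoint $p=2$. Ifrim and Tataru \cite{IT} proved that $\|u\|_{L^6(\R^2)}\lesssim\|u_0\|_2$. Ifrim, Martinez, and Tataru \cite{IMT} obtained $L^6$-based and bilinear bounds for data in negative Sobolev spaces, with constants that depend on the size of the data. For $p>2$, solutions with Fourier--Lebesgue or related data were constructed in \cite{VV,Gr,OW,HKV}. We are not aware of an earlier global bound in any of the spaces \eqref{adm} in terms of either norm, even for small data.\medskip

\noindent{\it Notation.} We put $\widehat f(\xi)=\int f(x)e^{-i\xi x}dx$. The symbol $f_1\lesssim f_2$ means $f_1\le Cf_2$, where $C$ may depend on the exponents but on nothing else. The Poisson kernel is $P_\eta(\sigma)=\pi^{-1}\eta/(\sigma^2+\eta^2)$, and $Pf(k)=(P_\eta*f)(\xi)$. For $F$ defined on $\C^+$, $n\ge1$, and $\gamma>0$, we write
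\[
\|F\|_{n,\gamma}^n=\iint_{\C^+}|F(k)|^n\eta^{\gamma-1}d\xi\, d\eta,\qquad
TF(k)=\int_1^\infty F(\xi+i\lambda\eta)\frac{d\lambda}{\lambda}.
\]

We show that the answer is yes in both cases.

\begin{theorem}\label{main}
Let $s,q,p$ satisfy \eqref{adm}. For every $u_0\in\Sch(\R)$, the solution of \eqref{nls} obeys
\begin{equation}\label{mainineq}
\|u\|_{L^s_tL^q_x(\R^2)}\lesssim\bigl\|(\log|a|^2)^{1/2}\bigr\|_{L^p(\R)}
\qquad\text{and}\qquad
\|u\|_{L^s_tL^q_x(\R^2)}\lesssim\|\widehat{u_0}\|_{L^p(\R)} .
\end{equation}
\end{theorem}

The constants do not depend on the data, so the second bound passes to data of infinite mass. By a solution we then mean the one given by the well-posedness theorem of \cite{HKV}, recalled at the end of Section 2.

\begin{corollary}\label{rough}
The second bound in \eqref{mainineq} holds for every $u_0$ with $\widehat{u_0}\in L^p(\R)$. In particular,
\[
\|u\|_{L^{3p'}(\R^2)}\lesssim\|u_0\|_{p'}\qquad\text{for all } u_0\in L^{p'}(\R),\quad \tfrac43<p'<2 .
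\]
\end{corollary}

\noindent{\bf Remark.} Replacing $u_0$ by $\epsilon u_0$ and sending $\epsilon\to0$ turns either bound in \eqref{mainineq} into the linear one. A free Gaussian wave lies in $L^s_tL^q_x$ only if $\frac1s+\frac1q<\frac12$, that is, only if $q>p$. So this condition, which reads $q>4$ when $s=q$, cannot be relaxed. The sign in \eqref{nls} is also essential, because the focusing equation has solitons.\medskip

Theorem \ref{main} comes from a finer estimate by a weighted Bergman norm of the harmonic function $\rho(k)=\log|a(k)|^2$. It is a nonlinear version of the refined Strichartz inequalities of the type introduced in \cite{MVV}.

\begin{theorem}\label{berg}
Assume \eqref{adm} and put $\ell=\min(s,q)$, $\gamma=\frac\ell p-1>0$. Then, for $u_0\in\Sch(\R)$,
\[
\|u\|_{L^s_tL^q_x(\R^2)}^2\lesssim\|\rho\|_{\ell/2,\gamma}.
\]
\end{theorem}

The proof has three ingredients. The first is a bound for $\sup_x|\arg\fA(x,k)|$, the quantity studied in \cite{Den}. The second is an identity showing that a weighted integral of $\arg\fA$ increases along the flow. The third is a winding number argument, which recovers $|u(t,x)|$ from the rates of increase. The last two replace the $L^4$ orthogonality and are treated in Section 2. We deal with the first one now.

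Put $N=|\fA|^2-|\fB|^2$. By \eqref{krein}, $\partial_xN=2\eta|\fB|^2$. Hence $N\ge1$, with equality for real $k$, and we can define
\[
r=\frac{\fB}{\fA},\qquad m=\frac{|\fB|^2}{N}=\frac{|r|^2}{1-|r|^2},\qquad
\log\fA=\int_{-\infty}^x\bar u\,r\,dy,\qquad \phi=\arg\fA=\Im\log\fA .
\]
We have $|r|<1$ and
\begin{equation}\label{ric}
\partial_xr=ikr+u-\bar u\,r^2,\qquad \partial_x\log N=2\eta m .
\end{equation}
If $\eta>0$, then $\fB\to0$ as $x\to+\infty$. Therefore
\begin{equation}\label{mass}
0\le\log N(x,k)\le 2\eta\int_\R m\,dy=\rho(k).
\end{equation}
By Lemma \ref{jost} in the Appendix, $r$ and $\log\fA$ are analytic in $\C^+$, continuous up to $\R$, and $O(|k|^{-1})$ at infinity. In particular, $\log|\fA|$ and $\rho$ are the Poisson integrals of their nonnegative boundary values. Let
\[
H=T\sqrt\rho,\qquad G=T(H^2).
\]
Both functions are finite, and they depend on $\rho$ only.

\begin{lemma}\label{maxl}
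For all $x\in\R$ and $k\in\C^+$, we have $|r(x,k)|\le\frac12H(k)$ and $|\phi(x,k)|\le\frac14G(k)$.
\end{lemma}

\begin{proof}
{\bf First step: the modulus.} For $\Im k\le0$, let $\tilde r(x,k)$ be the function $r$ built from the potential $-u(-\,\cdot\,)$ and evaluated at $(-x,-k)$. It solves the Riccati equation in \eqref{ric} and tends to zero as $x\to+\infty$. It is analytic in $\C^-$ and $O(|k|^{-1})$ at infinity. For real $k$, any two solutions $r_1,r_2$ with values in the unit disc satisfy
\[
\partial_x\log(1-r_1\bar r_2)=-\bar u r_1-u\bar r_2 .
\]
Thus the middle expression in
\begin{equation}\label{dir}
\sum_{n\ge1}\frac{|r^n-\tilde r^n|^2}{n}
=\log\frac{|1-r\bar{\tilde r}|^2}{(1-|r|^2)(1-|\tilde r|^2)}=\rho,\qquad k\in\R,
\end{equation}
is independent of $x$, and its limit at $+\infty$ is $\rho$. The first equality is the Taylor series of the logarithm. The idea of writing $\rho$ as a squared $\ell^2$ norm in this way is Suragan's \cite{Sur}. For $k\in\C^+$, Cauchy's formula gives
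\[
r(x,k)^n=\frac1{2\pi i}\int_\R\frac{r(x,\sigma)^n-\tilde r(x,\sigma)^n}{\sigma-k}\,d\sigma .
\]
Observe also that
\begin{equation}\label{ker}
\int_1^\infty P_{\lambda\eta}(\sigma)\frac{d\lambda}\lambda
=\frac1\pi\int_\eta^\infty\frac{dy}{\sigma^2+y^2}
\ge\frac1\pi\int_\eta^\infty\frac{y\,dy}{(\sigma^2+y^2)^{3/2}}=\frac1{\pi|\sigma+i\eta|}.
\end{equation}
Minkowski's inequality, \eqref{dir}, \eqref{ker}, and the bound $P\sqrt\rho\le\sqrt{P\rho}$ now yield
\begin{equation}\label{mbound}
|r|\le\sqrt{\log(1+m)}=\Bigl(\sum_{n\ge1}\frac{|r|^{2n}}n\Bigr)^{1/2}
\le\frac1{2\pi}\int_\R\frac{\sqrt{\rho(\sigma)}}{|\sigma-k|}\,d\sigma\le\frac12H(k).
\end{equation}

\noindent{\bf Second step: the argument.} For $\lambda\ge1$ we have $P_{\lambda\eta}\ge P_\eta/\lambda$, and so $H\ge2\sqrt\rho$. By \eqref{mass} and \eqref{mbound},
\[
\log|\fA|=\tfrac12\log N+\tfrac12\log(1+m)\le\tfrac14H^2 .
\]
Since $|P_\eta'|\le P_\eta/\eta$, the Cauchy--Riemann equations give
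$|\partial_\eta\phi|=|\partial_\xi\log|\fA||\le\eta^{-1}\log|\fA|$.
Integrating along the vertical ray from $k$ to infinity, where $\phi$ vanishes, we get $|\phi|\le T(\log|\fA|)\le\frac14G$.
\end{proof}

\noindent{\bf Remark.} Together with Lemma \ref{hardy}, this gives
$\|\sup_x|\arg\fA|\,\|_{n,\gamma}\lesssim\|\rho\|_{n,\gamma}$ for every $\gamma>0$. Thus the argument is controlled in Bergman norms, although its nontangential maximal function can be infinite by \cite{Den}. Our constant blows up as $\gamma\to0$. In Theorem \ref{berg} this happens only as $q\to p$, where the restriction estimate itself fails.

\section{A Morawetz identity, a winding number argument, and positive answers to Q1 and Q2}

In this section $u$ is a Schwartz solution of \eqref{nls}. The functions $r,m,\phi$ now depend on $(t,x,k)$, while $\rho,H,G$ do not depend on $t$. For $k\in\C^+$, define real functions $\alpha,\beta,\omega,W$ by
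\[
u\bar r=\alpha+i\beta,\qquad \omega=\alpha-\eta m,\qquad
W=(4+3m)\,\omega^2+m\beta^2+\eta^2m^3\ge0 .
\]

\begin{lemma}\label{mor}
For every $k\in\C^+$,
\begin{equation}\label{morid}
\frac d{dt}\int_\R m\,\phi\,dx=\int_\R W\,dx .
\end{equation}
Consequently,
\begin{equation}\label{morbd}
\iint_{\R^2}W(t,x,k)\,dx\,dt\le\frac{\rho(k)\,G(k)}{4\eta}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{jost}, $r$ is a Schwartz function of $x$ depending smoothly on $t$. This justifies the differentiations and the integrations by parts below. The same lemma gives
\begin{equation}\label{lax}
\partial_t\fA=i|u|^2\fA-(k\bar u+i\bar u_x)\fB,\qquad
\partial_t\fB=(iu_x-ku)\fA-i(k^2+|u|^2)\fB .
\end{equation}
It follows that $\partial_tN=-4\eta(\beta|\fA|^2+\xi|\fB|^2)$. Divide by $N$, differentiate in $x$, and use \eqref{ric} to get
\begin{equation}\label{mt}
m_t=-\partial_x\bigl(2\xi m+2(1+m)\beta\bigr).
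\end{equation}
The first equation in \eqref{lax} and the Riccati equation give, respectively,
\[
\phi_t=|u|^2+\xi\beta-\eta\alpha-\Re(u_x\bar r),\qquad
\alpha_x=\Re(u_x\bar r)+\xi\beta-\eta\alpha+|u|^2-\alpha^2+\beta^2 .
\]
Eliminating $\Re(u_x\bar r)$ and recalling the definition of $\phi$, we obtain
\begin{equation}\label{pt}
\phi_t=2|u|^2+2\xi\beta-2\eta\alpha-\alpha^2+\beta^2-\alpha_x,\qquad \phi_x=-\beta .
\end{equation}
We need two more relations. The first is algebraic, and the second follows from \eqref{ric}:
\begin{equation}\label{alg}
m|u|^2=(1+m)(\alpha^2+\beta^2),\qquad m_x=2(1+m)\,\omega .
\end{equation}
Insert \eqref{mt} and \eqref{pt} in $\int(m_t\phi+m\phi_t)\,dx$ and integrate by parts. The terms with $\xi$ cancel, and we are left with
\begin{align*}
\frac d{dt}\int_\R m\phi\,dx
&=\int_\R\Bigl(-2(1+m)\beta^2+m\bigl(2|u|^2-2\eta\alpha-\alpha^2+\beta^2\bigr)+m_x\alpha\Bigr)dx\\
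&=\int_\R\Bigl(m\beta^2+(2+m)\alpha^2-2\eta m\alpha+2(1+m)\omega\alpha\Bigr)dx,
\end{align*}
where \eqref{alg} was used in the second line. After the substitution $\alpha=\omega+\eta m$, the last integrand becomes
\[
m\beta^2+(4+3m)\omega^2+\eta^2m^3+4\eta m(1+m)\omega=W+\eta\,\partial_x(m^2).
\]
This proves \eqref{morid}. By \eqref{mass} and Lemma \ref{maxl}, $|\int m\phi\,dx|\le\rho G/(8\eta)$ at all times. Integrating \eqref{morid} in $t$ gives \eqref{morbd}.
\end{proof}

\noindent{\bf Remark.} Since $\phi=-\int_{-\infty}^x\beta\,dy$, the left side of \eqref{morid} involves an interaction Morawetz functional. For $k=i\eta$ and $\eta\to\infty$, one has $\eta^4W\to(\partial_x|u|^2)^2+|u|^6$, and \eqref{morid} becomes the identity of Planchon and Vega \cite{PV} and Colliander, Grillakis, and Tzirakis \cite{CGT}. Localizing that identity in frequency is the central idea of \cite{IT}, where the resulting errors are treated perturbatively. In \eqref{morid} the localization to frequencies within $\eta$ of $\xi$ is made by the Krein system itself, and there are no errors. Local conservation laws with a spectral parameter, like \eqref{mt} and \eqref{pt}, are classical \cite{FT}. They were used to prove local smoothing in \cite{HKV}.\medskip

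The next lemma involves neither the dynamics nor integration in $x$.

\begin{lemma}\label{point}
Let $0<\theta\le1$ and $q\ge2+2\theta$. At every point $(t,x)$,
\begin{equation}\label{pw}
|u|^q\lesssim\iint_{\C^+}(\eta|r|)^{q-2-2\theta}\,m^{1-\theta}\,W^\theta\,d\xi\,d\eta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $(t,x)$ with $u=u(t,x)\ne0$ and put $w(k)=\eta\,r(k)/u$. Since $m-|r|^2=m|r|^2$, we have
\[
\frac{|u|^2}{\eta}\bigl(\Re w-|w|^2\bigr)=\alpha-\eta|r|^2=\omega+\eta m|r|^2 .
\]
As $|r|^4\le m$, the square of the right side is at most $2\omega^2+2\eta^2m^3\le2W$. Also, $m\ge|r|^2$. So the integrand in \eqref{pw} is at least
\[
\tfrac12|u|^q\,\eta^{-2}\,\Psi(w),\qquad \Psi(w)=|w|^{q-4\theta}\bigl|\Re w-|w|^2\bigr|^{2\theta},
\]
and it suffices to show that $\iint_{\C^+}\Psi(w)\eta^{-2}d\xi\, d\eta\gtrsim1$. Note that $q\ge4\theta$ and $\Re w-|w|^2=\frac14-|w-\frac12|^2$. Hence
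\begin{equation}\label{psi}
\Psi(w)\ge4^{-q}\quad\text{if }|w-\tfrac12|\le\tfrac14,\qquad
\Psi(w)\ge\tfrac14|w|^q\quad\text{if }|w|\ge2 .
\end{equation}

The function $w$ is continuous on $\overline{\C^+}$ and vanishes on $\R$. By Lemma \ref{jost}, $r=iu/k+O(|k|^{-2})$ at infinity, so
\[
w(Re^{i\tau})=ie^{-i\tau}\sin\tau+O(R^{-1})=\tfrac12-\tfrac12e^{-2i\tau}+O(R^{-1}),\qquad 0\le\tau\le\pi .
\]
For large $R$, the image of the boundary of the half-disc $\{|k|<R,\ \eta>0\}$ therefore winds once around $\frac12$. Thus $w(k_0)=\frac12$ for some $k_0=\xi_0+i\eta_0\in\C^+$.

Pass to the variable $z=(k-k_0)/\eta_0$, $|z|<\frac12$, with area measure $d^2z$. Then $w=(1+\Im z)g(z)$, where $g=\eta_0r/u$ is analytic, and $\eta^{-2}d\xi\,d\eta\ge\frac49\,d^2z$. It remains to bound $J=\int_{|z|<1/2}\Psi(w)\,d^2z$ from below, and we may assume $J\le1$. In that case the second part of \eqref{psi} gives $\int_{|z|<1/2}|g|^qd^2z\lesssim1$. By Cauchy's estimates, $|g|+|g'|\lesssim1$ for $|z|\le\frac14$. Hence $|w-\frac12|\le\frac14$ on a disc $|z|\le c(q)$, and the first part of \eqref{psi} gives $J\gtrsim1$.
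\end{proof}

\begin{proof}[Proof of Theorem \ref{berg}]
Put $\theta=\ell/s\in(0,1]$ and $\nu=\ell-2-2\theta$. By \eqref{adm},
\begin{equation}\label{expo}
\nu+1-\frac\ell q=\gamma .
\end{equation}
We have $\nu\ge0$, because $\nu=s-4$ when $\ell=s$ and $\nu=\gamma$ when $\ell=q$. Thus $q-2-2\theta=(q-\ell)+\nu\ge0$, and Lemma \ref{point} applies.\medskip

\noindent{\bf First step: fixed time.} The Riccati equation gives $\partial_x|r|^2=-2\eta|r|^2+2\alpha(1-|r|^2)$, so $\partial_x|r|\le-\eta|r|+|u|$ for a.e.\ $x$. By H\"older's inequality,
\begin{equation}\label{bern}
\eta|r(t,x,k)|\le\eta\int_{-\infty}^xe^{-\eta(x-y)}|u(t,y)|\,dy\le\eta^{1/q}\|u(t)\|_q .
\end{equation}
In \eqref{pw}, estimate $(\eta|r|)^{q-\ell}$ by \eqref{bern} and $(\eta|r|)^\nu$ by Lemma \ref{maxl}. Then integrate in $x$, using H\"older's inequality and \eqref{mass}. This gives
\[
\|u(t)\|_q^q\lesssim\iint_{\C^+}\bigl(\eta^{1/q}\|u(t)\|_q\bigr)^{q-\ell}(\eta H)^\nu
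\Bigl(\frac\rho\eta\Bigr)^{1-\theta}\Bigl(\int_\R W\,dx\Bigr)^\theta d\xi\,d\eta .
\]
The norm $\|u(t)\|_q$ is finite, so we can cancel its powers. In view of \eqref{expo},
\begin{equation}\label{fixed}
\|u(t)\|_q^\ell\lesssim\iint_{\C^+}\eta^\gamma H^\nu\Bigl(\frac\rho\eta\Bigr)^{1-\theta}\Bigl(\int_\R W\,dx\Bigr)^\theta d\xi\,d\eta .
\end{equation}

\noindent{\bf Second step: integration in time.} Take the $L^{1/\theta}(\R)$ norm of \eqref{fixed} in $t$. By Minkowski's inequality and \eqref{morbd},
\[
\|u\|_{L^s_tL^q_x}^\ell\lesssim\iint_{\C^+}H^\nu\rho\,G^\theta\,\eta^{\gamma-1}d\xi\,d\eta
\le\|H\|_{\ell,\gamma}^\nu\,\|\rho\|_{\ell/2,\gamma}\,\|G\|_{\ell/2,\gamma}^\theta .
\]
The last step is H\"older's inequality, as $\nu+2+2\theta=\ell$. By Lemma \ref{hardy}(a),
\[
\|G\|_{\ell/2,\gamma}\lesssim\|H\|_{\ell,\gamma}^2\lesssim\|\rho\|_{\ell/2,\gamma}.
\]
Hence $\|u\|_{L^s_tL^q_x}^\ell\lesssim\|\rho\|_{\ell/2,\gamma}^{\ell/2}$.
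\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $1<\frac p2<\frac\ell2$, and $\rho$ is the Poisson integral of its boundary values. So Lemma \ref{hardy}(b) gives $\|\rho\|_{\ell/2,\gamma}\lesssim\|\rho\|_{L^{p/2}(\R)}$. Together with Theorem \ref{berg}, this answers Q1. By Lemma \ref{det} and then Lemma \ref{hardy}(b),
\[
\|\rho\|_{\ell/2,\gamma}\lesssim\bigl\|P|\widehat{u_0}|^2\bigr\|_{\ell/2,\gamma}\lesssim\|\widehat{u_0}\|_p^2,
\]
which answers Q2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rough}]
We use the following theorem of Harrop-Griffiths, Killip, and Vi\c san \cite{HKV}. For $\sigma>-\frac12$, the solution map of \eqref{nls} extends uniquely from $\Sch(\R)$ to a jointly continuous map $\R\times H^\sigma(\R)\to H^\sigma(\R)$.

Since $2<p<4$, H\"older's inequality gives $\|f\|_{H^{-1/4}}\lesssim\|\widehat f\|_p$. Choose $u_0^{(j)}\in\Sch(\R)$ whose Fourier transforms converge to $\widehat{u_0}$ in $L^p$. For each $t$, the solutions $u^{(j)}(t)$ converge to $u(t)$ in $H^{-1/4}$, so $\|u(t)\|_q\le\liminf_j\|u^{(j)}(t)\|_q$. Fatou's lemma in $t$ and Theorem \ref{main} give the first claim. For the second, take $s=q=3p'$ and apply the Hausdorff--Young inequality.
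\end{proof}

\section{Appendix}

The three facts below are essentially known. We prove them in the form used above.

\begin{lemma}\label{jost}
Let $u\in\Sch(\R)$. Then \eqref{krein} has a unique solution. It is bounded, analytic in $k\in\C^+$, and continuous up to $\R$. Uniformly in $x$,
\[
\fA=1+O(|k|^{-1}),\qquad \fB=iu(x)/k+O(|k|^{-2}),\qquad k\to\infty,\quad k\in\overline{\C^+},
\]
with constants depending on $u$. If $u\in C^\infty(\R;\Sch(\R))$ solves \eqref{nls}, then \eqref{lax} holds, $a$ does not depend on $t$, and $\fB\in C^\infty(\R;\Sch(\R))$ for each $k\in\C^+$.
\end{lemma}

\begin{proof}
Any solution of $\partial_xY=UY$ satisfies $\partial_x|Y|^2\le2|u||Y|^2$. So a solution that tends to zero at $-\infty$ vanishes identically, which gives uniqueness. The iteration of
\begin{equation}\label{volt}
\fA(x)=1+\int_{-\infty}^x\bar u\,\fB\,dy,\qquad \fB(x)=\int_{-\infty}^xe^{ik(x-y)}u\,\fA\,dy
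\end{equation}
converges uniformly. It yields the solution, its regularity in $k$, and the bound $|\fA|+|\fB|\le e^{\|u\|_1}$. Integration by parts gives
\[
\fB=\frac ik\,u\fA-\frac ik\int_{-\infty}^xe^{ik(x-y)}\bigl(u'\fA+|u|^2\fB\bigr)dy .
\]
Hence $\fB$ and $\fA-1$ are $O(|k|^{-1})$. One more integration by parts, in the term with $u'\fA$, shows that the last integral is $O(|k|^{-1})$ too. This proves the asymptotics.

Now let $u$ solve \eqref{nls} and put $Y=(\fA,\fB)^T$. Differentiating \eqref{volt} and \eqref{krein}, we see that all derivatives of $Y$ in $(t,x)$ are bounded in $x$, locally uniformly in $t$, and that $Y_t\to0$ as $x\to-\infty$. So $u\fA\in C^\infty(\R;\Sch(\R))$, and for $\eta>0$ the same is true of $\fB$ by \eqref{volt}. Put
\[
V=-kU+\begin{pmatrix}i|u|^2&-i\bar u_x\\ iu_x&-i|u|^2\end{pmatrix}.
\]
Direct multiplication shows that \eqref{nls} is equivalent to the Zakharov--Shabat equation $U_t-V_x+UV-VU=0$. Therefore $Z=Y_t-VY$ solves $\partial_xZ=UZ$. It tends to zero at $-\infty$, so $Z=0$, which is \eqref{lax}. Letting $x\to+\infty$ in \eqref{lax} gives $a_t=0$.
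\end{proof}

The next two inequalities are those of Hardy and of Hardy and Littlewood.

\begin{lemma}\label{hardy}
{\rm(a)} If $n\ge1$ and $\gamma>0$, then $\|TF\|_{n,\gamma}\le\frac n\gamma\|F\|_{n,\gamma}$.

{\rm(b)} If $1<n_0<n<\infty$ and $\gamma=\frac n{n_0}-1$, then $\|Pf\|_{n,\gamma}\lesssim\|f\|_{L^{n_0}(\R)}$.
\end{lemma}

\begin{proof}
A change of variables gives
\begin{equation}\label{dil}
\|F(\xi+i\lambda\eta)\|_{n,\gamma}=\lambda^{-\gamma/n}\|F\|_{n,\gamma},
\end{equation}
and (a) follows by Minkowski's inequality. In (b), assume $\|f\|_{n_0}=1$. Then $|Pf(k)|\le\min(Mf(\xi),\eta^{-1/n_0})$, where $M$ is the Hardy--Littlewood maximal operator. Splitting the integral at $\eta=(Mf(\xi))^{-n_0}$, we get
\[
\int_0^\infty|Pf(\xi+i\eta)|^n\eta^{\gamma-1}d\eta\le(1+\gamma^{-1})(Mf(\xi))^{n_0}.
\]
The maximal theorem finishes the proof.
\end{proof}

The last lemma compares $\rho$ with the linear Fourier transform. It uses the perturbation determinant and the Hilbert--Schmidt norm from Killip, Vi\c san, and Zhang \cite{KVZ}. We need only an upper bound, so no smallness is required.

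\begin{lemma}\label{det}
For $u\in\Sch(\R)$, $n\ge1$, and $\gamma>0$, we have $\|\rho\|_{n,\gamma}\lesssim\|P|\widehat u|^2\|_{n,\gamma}$.
\end{lemma}

\begin{proof}
Fix $k\in\C^+$. Iterating \eqref{volt}, we get
\begin{equation}\label{series}
a(k)=1+\sum_{j\ge1}\ \int_{x_1<y_1<\dots<x_j<y_j}\ \prod_{l=1}^ju(x_l)\bar u(y_l)e^{ik(y_l-x_l)}\,dx\,dy .
\end{equation}
Let $E$ be the operator on $L^2(\R)$ with kernel $E(y,x)=\chi_{x<y}\,e^{ik(y-x)/2}$, and let $E^T$ be its transpose. Both $\bar uE$ and $uE^T$ are Hilbert--Schmidt. The $j$-th exterior power of their product has trace
\[
\int_{x_1<\dots<x_j}\int_{y_1<\dots<y_j}\bigl(\det[E(y_l,x_{l'})]\bigr)^2\prod_{l=1}^ju(x_l)\bar u(y_l)\,dy\,dx .
\]
Each row of $[\chi_{x_{l'}<y_l}]$ is a string of ones followed by zeros, and the number of ones does not decrease with $l$. So this determinant equals $1$ if $x_1<y_1<\dots<x_j<y_j$, and it vanishes a.e.\ otherwise. Comparing with \eqref{series}, we find $a=\det(I+\bar uE\,uE^T)$.

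Write $E=S^2$, where $S$ is the Fourier multiplier with symbol $(i\sigma-ik/2)^{-1/2}$. The operators $SuS^T$ and $S^T\bar uS$ have the same finite Hilbert--Schmidt norm, which we compute on the Fourier side. By cyclicity, $a=\det(I+S^T\bar uS\cdot SuS^T)$. Hence
\[
\rho(k)\le2\|SuS^T\|_{HS}^2
=\frac1{2\pi^2}\iint_{\R^2}\frac{|\widehat u(\xi+\sigma+\tau)|^2}{|\sigma+i\eta/2|\,|\tau+i\eta/2|}\,d\sigma\,d\tau .
\]
Use $|\sigma+i\eta/2|\ge\frac12|\sigma+i\eta|$, the bound \eqref{ker}, and $P_y*P_{y'}=P_{y+y'}$ to obtain
\[
\rho(k)\le2\int_1^\infty\!\!\int_1^\infty\bigl(P|\widehat u|^2\bigr)\bigl(\xi+i(\lambda+\lambda')\eta\bigr)\frac{d\lambda\,d\lambda'}{\lambda\lambda'} .
\]
Since $\lambda+\lambda'\ge\sqrt{\lambda\lambda'}$, Minkowski's inequality and \eqref{dil} give the claim with the constant $8(n/\gamma)^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CK} M. Christ and A. Kiselev. WKB asymptotic behavior of almost all generalized eigenfunctions for one-dimensional Schr\"odinger operators with slowly decaying potentials. {\it J. Funct. Anal.}, 179:426--447, 2001.

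\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations. {\it Comm. Pure Appl. Math.}, 62:920--968, 2009.

\bibitem{DKr} S. A. Denisov. Continuous analogs of polynomials orthogonal on the unit circle and Kre\u\i n systems. {\it Int. Math. Res. Surv.}, Art. ID 54517, 2006.

\bibitem{Den} S. A. Denisov. The strong version of nonlinear Carleson conjecture fails. arXiv:2605.01658, 2026.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan. {\it Hamiltonian methods in the theory of solitons}. Springer, Berlin, 2007.

\bibitem{Fef} C. Fefferman. Inequalities for strongly singular convolution operators. {\it Acta Math.}, 124:9--36, 1970.

\bibitem{Gr} A. Gr\"unrock. Bi- and trilinear Schr\"odinger estimates in one space dimension with applications to cubic NLS and DNLS. {\it Int. Math. Res. Not.}, (41):2525--2558, 2005.

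\bibitem{HKV} B. Harrop-Griffiths, R. Killip, and M. Vi\c san. Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. {\it Forum Math. Pi}, 12:e6, 2024.

\bibitem{IMT} M. Ifrim, R. Martinez, and D. Tataru. Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS. arXiv:2608.17156, 2026.

\bibitem{IT} M. Ifrim and D. Tataru. Global solutions for 1D cubic defocusing dispersive equations: Part I. {\it Forum Math. Pi}, 11:e31, 2023.

\bibitem{KVZ} R. Killip, M. Vi\c san, and X. Zhang. Low regularity conservation laws for integrable PDE. {\it Geom. Funct. Anal.}, 28:1062--1090, 2018.

\bibitem{MVV} A. Moyua, A. Vargas, and L. Vega. Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$. {\it Duke Math. J.}, 96:547--574, 1999.

\bibitem{OW} T. Oh and Y. Wang. Global well-posedness of the one-dimensional cubic nonlinear Schr\"odinger equation in almost critical spaces. {\it J. Differential Equations}, 269:612--640, 2020.

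\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. {\it Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:261--290, 2009.

\bibitem{Sur} D. Suragan. The nonlinear Hausdorff--Young inequality. arXiv:2608.15895, 2026.

\bibitem{TT} T. Tao and C. Thiele. Nonlinear Fourier analysis. arXiv:1201.5129, 2012.

\bibitem{VV} A. Vargas and L. Vega. Global wellposedness for 1D non-linear Schr\"odinger equation for data with an infinite $L^2$ norm. {\it J. Math. Pures Appl.}, 80:1029--1044, 2001.

\bibitem{Zyg} A. Zygmund. On Fourier coefficients and transforms of functions of two variables. {\it Studia Math.}, 50:189--201, 1974.

\end{thebibliography}

\end{document}
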